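\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,mathtools,fullpage,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Qp}{\Q_{p}}
\newcommand{\Zp}{\Z_{p}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\Sel}{\mathrm{Sel}}
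\newcommand{\FJ}{\mathrm{FJ}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Dcris}{D_{\mathrm{cris}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Tame derivatives and the non-ordinary main conjecture for $\GSp_{4}$ and $\GL_{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove one divisibility of the cyclotomic Iwasawa main conjecture at non-ordinary primes for regular algebraic symplectic cuspidal representations of $\GL_{2n}/\Q$ with large Galois image. For every $n$, every weight and every regular refinement of non-critical slope, the characteristic ideal of the analytic Selmer group divides the unbounded $p$-adic $L$-function. This extends to arbitrary rank the bound proved by Kato for modular forms. As an application we bound the Selmer groups of non-ordinary Siegel modular forms of genus $2$.
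\end{abstract}

\tableofcontents

\section{Introduction}

This article addresses the arithmetic question behind \cite{Roc22}. There Rockwood shows that the cohomology classes attached to a spherical pair vary in families of finite slope, and so extends the Lemma--Flach classes to non-ordinary Siegel modular forms. One wants such classes in order to bound a Selmer group by a $p$-adic $L$-function. For elliptic modular forms of finite slope this bound is a theorem of Kato \cite{Kat04}, in the formulation of Pottharst \cite{Pot12}. Loeffler and Zerbes have proved cases of it for non-ordinary Rankin--Selberg convolutions \cite{LZ25} and, building on \cite{LSZ22}, for $\GSp_{4}$ at ordinary primes \cite{LZ20}. For $\GSp_{4}$ at a non-ordinary prime the Euler system method needs an explicit reciprocity law, which is left as an expectation at the end of \cite{Roc22}.

In this paper we prove the bound at non-ordinary primes, for $\GSp_{4}$ and more generally for symplectic representations of $\GL_{2n}$. The $p$-adic $L$-function is that of Barrera Salazar, Dimitrov and Williams \cite{BDW21}, which comes from the spherical pair $(\GL_{2n}, \GL_{n} \times \GL_{n})$.

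The proof uses neither an Euler system nor a reciprocity law. We twist the $p$-adic $L$-function $\cL$ and the determinant $\cD$ of the Selmer complex by characters ramified at $r$ auxiliary primes where the Euler factor vanishes. We then show that their $r$-fold derivatives in these tame directions satisfy
\begin{equation} \label{eq:intro}
\cL \cdot \partial \cD = (\text{unit}) \cdot \cD \cdot \partial \cL .
\end{equation}
The primes can be chosen so that $\partial \cD$ does not vanish at any one given point, and so $\cD$ divides $\cL$. Since \eqref{eq:intro} is an identity, it can be checked at classical points one at a time, with constants depending arbitrarily on the point. At a classical point we deduce it from congruences between Eisenstein series and cusp forms of one fixed weight on $\mathrm{U}(n+1,n+1)$. No $p$-adic family of Eisenstein series is required, which is why ordinarity plays no role.

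Several ideas are borrowed. Formula \eqref{eq:intro} is of the type conjectured by Mazur and Tate \cite{MT87}. The use of Eisenstein congruences to prove a derivative formula follows Dasgupta, Darmon and Pollack \cite{DDP11}. That congruences at auxiliary levels can bound Selmer groups from above is an idea of Urban (see \cite{Urb21}), and that tame derivatives of modular symbols control Selmer groups is an idea of Kurihara \cite{Kur14}. Our Eisenstein series and lattices are modelled on \cite{SU14}, \cite{EW16} and \cite{Wan19}, where they give lower bounds. We choose primes as in \cite{MR04}, using the ultraprimes of Sweeting \cite{Swe20}.

The paper is arranged as follows.
\begin{itemize}
\item In \S\ref{sec:setup} we fix notation and recall Selmer complexes and ultraprimes.
\item In \S\ref{sec:tame} we add tame variables to both sides of the main conjecture.
\item In \S\ref{sec:eis} we construct bounded families of Klingen Eisenstein series and compute a Fourier--Jacobi period.
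\item In \S\ref{sec:cong} we bound the denominators of these series by Selmer groups.
\item In \S\ref{sec:deriv} we prove \eqref{eq:intro} when the weight is large compared with the slope.
\item In \S\ref{sec:fam} we reach all weights along a Coleman family and prove the main theorem.
\begin{theorem} \label{thm:main}
Let $\pi$ be a regular algebraic symplectic cuspidal representation of $\GL_{2n}(\A)$, unramified at a prime $p > 4n+1$. Suppose that the image of its $p$-adic Galois representation $V$ contains a conjugate of $\Sp_{2n}(\Zp)$. Let $\tilde{\pi}$ be a regular refinement of non-critical slope, and let $\cW$ be a component of cyclotomic weight space on which $L_{p}(\tilde{\pi})$ is not identically zero. Then over $\cW$ the group $\tilde{H}^{1}_{f}(\tilde{\pi})$ vanishes, $\tilde{H}^{2}_{f}(\tilde{\pi})$ is torsion, and
$$
\mathrm{char}\, \tilde{H}^{2}_{f}(\tilde{\pi}) \ \big| \ L_{p}(\tilde{\pi}).
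$$
If $L(\pi, s)$ has more than one critical value, this applies to every component.
\end{theorem}
The terms are defined in \S\ref{sec:setup}.
\item In \S\ref{sec:gsp4} we apply the theorem to Siegel modular forms of genus $2$.
\begin{remark}
We do not prove the opposite divisibility. Since $p$ is invertible in the ring of analytic functions on $\cW$, the theorem says nothing about $\mu$-invariants. We use the endoscopic classification for quasi-split unitary groups \cite{Mok15}; for the weighted fundamental lemma on which it rests, see \cite{HD26}.
\end{remark}
\end{itemize}

\section{Setup} \label{sec:setup}

We fix $n \geq 1$, a prime $p > 4n+1$ and an isomorphism $\C \cong \overline{\Q}_{p}$.
\begin{itemize}
\item $L/\Qp$ is a finite extension with ring of integers $\cO$, enlarged when convenient. The cyclotomic character $\eps$ has Hodge--Tate weight $1$. Euler factors use geometric Frobenius elements, which correspond to uniformisers.
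\item $\cW$ is one connected component of the rigid space of characters of $\mathrm{Gal}(\Q(\mu_{p^{\infty}})/\Q)$. Its ring of analytic functions is $\cH$, and $\Lambda \subset \cH$ is the Iwasawa algebra. A function has \textit{order} $h$ if it is $O(\log^{h})$. Such a function is zero if, for more than $h$ integers $j$, it vanishes at almost all $\eps^{j}\theta \in \cW$ with $\theta$ of finite order.
\item $\pi$ is a regular algebraic cuspidal representation of $\GL_{2n}(\A)$, unramified at $p$, which is \textit{symplectic}: $L(\pi, \wedge^{2}, s)$ has a pole at $s = 1$. Its weight is $(\lambda_{1}, \ldots, \lambda_{n}, -\lambda_{n}, \ldots, -\lambda_{1})$. A character $\eps^{j}\theta$ is \textit{critical} if $|j| \leq \lambda_{n}$.
\item $V \cong V^{*}(1)$ is the symplectic Galois representation with $L(V, s) = L(\pi, s + \frac{1}{2})$. It is pure of weight $-1$ at every place \cite{Car12, Car14}. It is crystalline at $p$ with weights $k_{i}$ and $1 - k_{i}$, where $k_{i} = \lambda_{i} + n + 1 - i$ for $1 \leq i \leq n$.
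\item A \textit{regular refinement} $\tilde{\pi}$ is a $\varphi$-stable Lagrangian subspace of $\Dcris(V)$ on which $\det \varphi$ is a simple eigenvalue of $\varphi$ on $\wedge^{n}\Dcris(V)$. Its \textit{slope} is $h = v_{p}(\det \varphi) + \sum k_{i}$. We assume that the slope is \textit{non-critical}, $h < 2\lambda_{n} + 1$, and we put
$$
h^{+} = h + \sum_{i}(k_{1} - k_{i}).
$$
\item $K$ is an imaginary quadratic field in which $p$ splits, and which is ramified at some prime where $\pi$ is unramified. Its character is $\eta$. $S$ is a finite set of primes containing $2$, $p$ and the primes ramified in $\pi$ or $K$.
\item $F$ is the field generated by all $p$-power roots of all rational numbers. The closed second derived subgroup $G_{\Q}''$ is contained in $G_{KF}$.
\end{itemize}
Until \S\ref{sec:fam} we assume only the following consequence of the hypothesis of Theorem \ref{thm:main}.
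\begin{itemize}
\item[(Im)] The reduction of $V|_{G_{K}}$ is absolutely irreducible, and $V(G_{\Q}'')$ is a Zariski dense subgroup of $\Sp_{2n}$ containing $-1$.
\end{itemize}

\subsection{Selmer complexes and $p$-adic $L$-functions} \label{sec:selmer}

The refinement gives an exact sequence $0 \to D^{+} \to D_{\mathrm{rig}}^{\dagger}(V) \to D^{-} \to 0$ of $(\varphi, \Gamma)$-modules. By weak admissibility and the bound on $h$, the weights of $D^{+}$ are the $k_{i}$. By purity no eigenvalue of $\varphi$ is a power of $p$ times a root of unity. Hence $H^{0}$ and $H^{2}$ of $D^{\pm} \otimes x^{-1}$ vanish for all $x \in \cW$, and $H^{1}_{\Iw}(D^{-})$ is free of rank $n$ over $\cH$. For critical $x$ we have
\begin{equation} \label{eq:panch}
H^{1}(D^{+} \otimes x^{-1}) = H^{1}_{f}(\Qp, V \otimes x^{-1}) = H^{1}_{g}(\Qp, V \otimes x^{-1}).
\end{equation}
Let $\tilde{H}^{i}_{f}(\tilde{\pi})$ be the cohomology of Pottharst's Selmer complex \cite{Pot13} for the family $V \otimes x^{-1}$ over $\cW$, with the local condition $D^{+}$ at $p$ and unramified conditions elsewhere. Locally on $\cW$ this complex is a square matrix in degrees $1$ and $2$. If its determinant is non-zero then $\tilde{H}^{1}_{f} = 0$, and the determinant generates $\mathrm{char}\, \tilde{H}^{2}_{f}$.

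By \cite[Theorem A]{BDW21}, a parahoric overconvergent eigenclass $\Phi_{\tilde{\pi}}$ gives a function $L_{p}(\tilde{\pi}) \in \cH$ of order $h$. Its value at a critical $\eps^{j}\theta$ is an explicit multiple of $L(\pi \otimes \theta, j + \frac{1}{2})$, and the multiple is non-zero because $\pi_{p}$ is tempered. If $\lambda_{n} \geq 1$ then the Euler product converges at $j = 1$, so $L_{p}(\tilde{\pi}) \neq 0$.

\subsection{Tame characters and ultraprimes} \label{sec:ultra}

\begin{definition}
A \textit{tame level of depth $a$} is a finite set $Q$ of primes outside $S$ which split completely in $\Q(\mu_{p^{a}}, v^{1/p^{a}} : v \in S)$, together with surjections $\ell_{q} : \mathrm{Gal}(\Q(\mu_{q})/\Q) \to \Z/p^{a}$. We put $\Delta = (\Z/p^{a})^{Q}$ and identify functions of the characters $\chi$ of $\Delta$ with elements of $\overline{\Q}_{p}[\Delta]$. A collection of such functions, one for each tame level, is \textit{bounded} if their coefficients in the group ring are bounded in terms of $|Q|$ alone.
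\end{definition}

Each $\chi$ is trivial on the decomposition groups at $S$ and at $\infty$. We write $L^{SQ}$ for an $L$-function without its factors at $S \cup Q \cup \{\infty\}$.

Fix a non-principal ultrafilter on the integers $a \geq 1$; limits over $a$ are taken along it. Let $\bG \supset \bG_{F} \supset \bG_{KF}$ be the ultrapowers of $G_{\Q} \supset G_{F} \supset G_{KF}$. Taking limits gives the \textit{standard part} $\bG \to G_{\Q}$, through which $\bG$ acts on continuous representations.

\begin{definition}
An \textit{ultraprime} is a sequence $\bq = (q_{a})$ of primes, with $q_{a}$ split in $\Q(\mu_{p^{a}}, v^{1/p^{a}} : v \leq a)$, together with choices of $\ell_{q_{a}}$ and of arithmetic Frobenius elements. These define a homomorphism $\ell_{\bq} : \bG \to \Zp$ and an element $\sigma_{\bq} \in \bG$ with standard part in $G_{F}$.
\end{definition}

A finite set $\bQ$ of ultraprimes gives a tame level of depth $a$ for most $a$. We write $1 + y_{\bq}$ for the generators of $\Delta$, and $\chi_{y} = \prod (1 + y_{\bq})^{\ell_{\bq}}$. Let $\mathfrak{C}$ be the complete field of bounded sequences in $\C_{p}$ modulo those with limit zero. A bounded collection has a coefficientwise limit in $\cO_{\mathfrak{C}}[[y]][1/p]$, and taking limits respects sums and products.

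We use the patched cohomology of \cite[\S2]{Swe20}. Let $M$ be a continuous representation of $G_{\Q, S}$ twisted by a power of $\chi_{t}$, where $t$ is an $L$-point of the open polydisc. A lattice in $M$, reduced modulo $p^{k}$, is a module for $G_{\Q, S \cup Q_{a}}$ when $a$ is large. We take the ultraproduct of its cohomology groups, pass to the limit over $k$, and invert $p$. The finite groups involved have order bounded independently of $a$, so long exact sequences and Poitou--Tate duality remain valid. Similarly, minimal complexes computing cohomology over $\cO[\Delta]$ have bounded ranks, and the limits of their matrices compute the patched groups. The patched $H^{1}$ embeds in $H^{1}(\bG, M)$.

If $M$ is ramified at $\bq$, then inertia acts by a non-trivial scalar and the local cohomology vanishes. Otherwise
$$
H^{1}_{\mathrm{ur}}(\bq, M) = M/(\sigma_{\bq} - 1),
$$
and cup product with $\ell_{\bq}$ maps this group isomorphically onto $H^{2}(\bq, M)$. By Chebotarev's theorem, given $g \in \bG_{F}$ and finitely many characters $\ell_{\bq}$ and cocycles, there is a new ultraprime whose Frobenius has the same standard part and the same values as $g$. The values of the $\ell_{\bq}$ may be prescribed independently of the standard part.

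\begin{remark} \label{rem:diag}
An identity between limits says that, for every $k$, its first $k$ coefficients agree modulo $p^{k}$ at level $a$ for most $a$. Given a sequence of such identities, we can choose one such index $a_{k} \geq k$ for the $k$th identity and form new ultraprimes $(q_{a_{k}})_{k}$. If the other data converge, we obtain the limiting identity for the new ultraprimes. We call this a \textit{diagonal argument}.
\end{remark}

\section{Tame variables} \label{sec:tame}

\subsection{Analytic $p$-adic $L$-functions}

Let $\Phi$ be any overconvergent eigenclass for $\tilde{\pi}$ whose level is maximal outside $S$. Let $\cL \in \cH$ be its image under the evaluation map of \cite{BDW21}. For $\Phi = \Phi_{\tilde{\pi}}$ this is $L_{p}(\tilde{\pi})$.

\begin{proposition} \label{prop:an}
There are elements $\cL_{Q} \in \cH[\Delta] \otimes \overline{\Q}_{p}$, of order $h$ uniformly in $Q$, such that $\cL_{\emptyset} = \cL$ and
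$$
\cL_{Q}(x, \chi) = e(x) \, L^{SQ}(\pi \otimes \theta\chi, j + \tfrac{1}{2})
$$
for all critical $x = \eps^{j}\theta$ with $\theta$ ramified. The factor $e(x)$ is independent of $Q$ and $\chi$, and is non-zero if $\Phi = \Phi_{\tilde{\pi}}$. If $\Phi$ varies in a family over an affinoid $\Omega$, then the $\cL_{Q}$ are analytic and uniformly bounded on $\Omega \times B$ for every affinoid $B \subset \cW$.
\end{proposition}

\begin{proof}
Put $H = \GL_{n} \times \GL_{n}$. The evaluation map translates $\Phi$ at $p$, pulls it back to a locally symmetric space for $H$, and integrates over the connected components, keeping track of the class of $\det h_{1}/\det h_{2}$. We may also translate by any $g \in \GL_{2n}(\A_{f}^{p})$ and shrink the level of $H$ away from $p$ accordingly. This preserves all lattices in the coefficient modules. So the growth estimates of \cite{BDW21}, for one weight or for a family, hold with constants independent of $g$ and of that level.

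For $q \in Q$ and $X \in M_{n}(\F_{q})$ we translate by $g_{X} = \begin{psmallmatrix} 1 & X/q \\ & 1 \end{psmallmatrix}$, and take as level the stabiliser $H_{X}$ of $X$ in $H(\Z_{q})$. Let $\psi_{q}$ be the unramified additive character of the Shalika model, and put
$$
c_{\chi}(X) = q^{-n^{2}} \sum_{Y \in \GL_{n}(\F_{q})} \chi_{q}(\det Y)^{-1} \psi_{q}(-\mathrm{tr}(XY)/q).
$$
This is an integral element of the group ring, and $c_{\chi}(h_{1}Xh_{2}^{-1}) = \chi_{q}(\det h_{1}/\det h_{2}) c_{\chi}(X)$. In particular it is fixed by the image of $H_{X}$ in $\Delta$, so its product with the evaluation at level $H_{X}$ is well defined. We define $\cL_{Q}$ by summing these products over the $H(\Z_{q})$-orbits of $X$, for all $q \in Q$ at once.

The value at $(x, \chi)$ is a Friedberg--Jacquet integral \cite{FJ93} whose vector at $q$ is $\sum_{X} c_{\chi}(X) g_{X} W^{\circ}$, where $W^{\circ}$ is the spherical Shalika function with $W^{\circ}(1) = 1$. Its value at $\mathrm{diag}(A, 1)$ is
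$$
W^{\circ}(\mathrm{diag}(A, 1)) \sum_{X} c_{\chi}(X) \psi_{q}(\mathrm{tr}(AX)/q).
$$
The first factor is supported on $M_{n}(\Z_{q})$. By Fourier inversion the product is $\chi_{q}(\det A)^{-1}$ on $\GL_{n}(\Z_{q})$ and zero elsewhere, so the local integral at $q$ is $1$. The local integrals at $S$ and $\infty$ do not depend on $\chi$, and they make up $e(x)$.
\end{proof}

\subsection{Algebraic $p$-adic $L$-functions}

Let $T \subset V$ be a stable lattice. By (Im) and the Euler characteristic formula, $R\Gamma(G_{\Q, S \cup Q}, T \otimes x^{-1}\chi^{-1})$ is represented by a complex $d : C^{1} \to C^{2}$ of free $\Lambda[\Delta]$-modules. Their ranks are bounded in terms of $|Q|$, and $\mathrm{rk}\, C^{1} = \mathrm{rk}\, C^{2} + n$. The local complex at $p$ is a fixed complex tensored with $\cO[\Delta]$. Composing with a fixed map from it to $H^{1}_{\Iw}(D^{-})[-1] \cong \cH^{n}[-1]$ gives $\mathrm{loc} : C^{1} \to \cH[\Delta]^{n}$.

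\begin{definition}
We put $\cD_{Q} = \det(d, \mathrm{loc}) \in \cH[\Delta]$, which is well defined up to $\Lambda[\Delta]^{\times}$, and $\cD = \cD_{\emptyset}$. We write $\cD^{\eta}_{Q}$ for the same object attached to $\pi \otimes \eta$.
\end{definition}

No condition is imposed at $Q$. Imposing the unramified conditions at $S \smallsetminus \{p\}$ divides $\cD_{Q}$ by a non-zero product of Euler factors $P_{S} \in \cH$, which is independent of $Q$ and $\chi$. In particular $\cD/P_{S}$ is the determinant of the Selmer complex of \S\ref{sec:selmer}.

\begin{lemma} \label{lem:growth}
There is a non-zero $\delta \in \cH$ such that $\delta \cD_{Q}$ has order $nh^{+}$, uniformly in $Q$.
\end{lemma}

\begin{proof}
After twisting by $\eps^{k_{1} - 1}$ the weights of $V$ are non-negative. The eigenvalues of $\varphi$ on $\Dcris(D^{-})$ then have valuations $-h_{i}$, with $h_{i} \geq 0$ and $\sum h_{i} = h^{+}$. The projection of Perrin-Riou's regulator to a quotient of $\Dcris$ with slopes at least $-h^{+}$ takes values in functions of order $h^{+}$ \cite[\S4]{LZ14}. The projection to $\Dcris(D^{-})$ factors through the injective map $1 - \varphi$ on $H^{1}_{\Iw}(D^{-})$. Take $\delta$ to be the determinant of this map.
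\end{proof}

Let $\cL_{\bQ}(x, y)$ and $\cD_{\bQ}(x, y)$ be the limits attached to a set $\bQ$ of ultraprimes. Since $x(\sigma_{\bq}) = 1$, the Euler factor at $\bq$ tends to
$$
P_{\bq}(y) = \det\big(1 - \chi_{y}(\sigma_{\bq})^{-1} V(\sigma_{\bq})\big).
$$
Setting $y_{\bq} = 0$ gives
\begin{equation} \label{eq:euler}
\cL_{\bQ}|_{y_{\bq} = 0} = P_{\bq} \, \cL_{\bQ \smallsetminus \bq}, \qquad \cD_{\bQ}|_{y_{\bq} = 0} = u \, P_{\bq} \, \cD_{\bQ \smallsetminus \bq}, \qquad u \in \Lambda[[y]]^{\times}.
\end{equation}
The first formula follows from Proposition \ref{prop:an}, as $h < 2\lambda_{n} + 1$. The second follows from the localisation triangle at $q$ and the self-duality of $V$.

\begin{lemma} \label{lem:order}
Let $\bM$ and $\bQ$ be disjoint, and let $b$ be a point of the polydisc of $\bM \cup \bQ$ at which $y_{\bq}$ and $P_{\bq}$ vanish for all $\bq \in \bQ$. Then $\cL_{\bM \cup \bQ}(x, \cdot)$ and $\cD_{\bM \cup \bQ}(x, \cdot)$ vanish to order at least $|\bQ|$ at $b$.
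\end{lemma}

\begin{proof}
A monomial of degree less than $|\bQ|$ omits some $y_{\bq}$, so it survives on setting $y_{\bq} = 0$. Now use \eqref{eq:euler} and induction.
\end{proof}

We write $\partial$ for the coefficient of $\prod_{\bq \in \bQ} y_{\bq}$.

\subsection{Choosing ultraprimes}

Let $\bM$ be a possibly empty set of ultraprimes. Let $M$ be an absolutely irreducible representation as in \S\ref{sec:ultra}, ramified at every member of $\bM$. Fix local conditions at $S$, with Selmer group $\Sel$ and dual Selmer group $\Sel^{*}$. We assume that $\Sel$ is the $H^{1}$ of the Selmer complex and that $r = \dim \Sel \leq \dim \Sel^{*}$.

\begin{lemma} \label{lem:primes}
Let $\sigma \in \bG_{F}$ satisfy $\dim M/(\sigma - 1) = 1$. Let $\bH \subset \bG_{KF}$ be a normal subgroup of $\bG$ acting trivially on $M$. Suppose that some element of $\bG_{F}$ is central modulo $\bH$ and acts on $M$ by a scalar other than $1$. Then there are $\gamma_{1}, \ldots, \gamma_{r} \in \bH$ with the following property. If $\bQ$ consists of ultraprimes chosen from the $\gamma_{i}\sigma$ as in \S\ref{sec:ultra}, then the first differential of a minimal Selmer complex for $M \otimes \chi_{y}^{-1}$ over $L[[y]]$ has a maximal minor
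$$
c \, y_{1} \cdots y_{r} + (\text{terms of higher degree}), \qquad c \neq 0 .
$$
The same holds for $M \otimes \chi_{y}^{-2}$.
\end{lemma}

\begin{proof}
The central element shows that restriction to $\bH$ is injective on $\Sel$ and on $\Sel^{*}$. By irreducibility, the values on $\bH$ of a non-zero class span $M$, or $M^{*}(1)$. So the functionals $\xi \mapsto \xi(\gamma) \bmod (\sigma - 1)$, for $\gamma \in \bH$, span the duals of both Selmer groups.

Fix an $r$-dimensional subspace of $\Sel^{*}$. Since $\xi(\gamma\sigma) = \xi(\gamma) + \xi(\sigma)$, the determinants of evaluation at the $\gamma_{i}\sigma$, on $\Sel$ and on this subspace, are non-zero polynomials in these functionals. The image of $\bH$ is an additive group, so its Zariski closure is a vector space, and the two determinants can be made non-zero simultaneously. Then $\Sel \cong \bigoplus H^{1}_{\mathrm{ur}}(\bq_{i}, M)$, and $\Sel^{*}$ surjects onto $\bigoplus H^{1}_{\mathrm{ur}}(\bq_{i}, M^{*}(1))$. By Poitou--Tate duality, relaxing the conditions at $\bQ$ does not enlarge $\Sel$.

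The linear part of the differential is therefore the map on $\Sel$ given by cup product with $-\sum y_{i}\ell_{\bq_{i}}$. Localise it at $\bq_{k}$. For $i \neq k$ we get a cup product of unramified classes, which is zero. For $i = k$ we get the isomorphism $H^{1}_{\mathrm{ur}} \cong H^{2}$. So the composite with localisation is $\mathrm{diag}(y_{i})$ times an invertible matrix.
\end{proof}

\section{Eisenstein series on unitary groups} \label{sec:eis}

\subsection{Holomorphic forms}

Let $\mathrm{U}_{m}$ be the quasi-split group $\mathrm{U}(m, m)$ for $K/\Q$, and put $G = \mathrm{U}_{n}$ and $G' = \mathrm{U}_{n+1}$. Let $P \subset G'$ be the stabiliser of an isotropic line. It has Levi subgroup $\mathrm{Res}_{K/\Q}\mathbb{G}_{m} \times G$, and its unipotent radical $U$ is a Heisenberg group. Let $w$ be the Weyl element commuting with $G$ for which $PwU$ is open.

A weight for $\mathrm{U}_{m}$ is a pair of decreasing $m$-tuples of integers. We regard a holomorphic form as a function
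$$
A(Z, g) = \sum_{\beta} a(\beta, g) e^{2\pi i \, \mathrm{tr} \beta Z}
$$
on the product of the tube domain with $\mathrm{U}_{m}(\A_{f})$. A family $A_{\chi}$ is \textit{bounded} if the functions $\chi \mapsto a_{\chi}(\beta, g)$ have a common bound for all $\beta$ and all $g \in \mathrm{U}_{m}(\A_{f}^{p})$. Products and integral Hecke operators away from $p$ preserve boundedness. The constant term along $P$ of a holomorphic form on $G'$ is a function from $G'(\A_{f})$ to holomorphic forms on $G$, and it vanishes exactly for cusp forms.

Fix a Hecke character $\mu$ of $K$ extending $\eta$, with infinity type chosen so that the theta series of a positive Hermitian line have scalar weight $(1; 0)$. We enlarge $S$ to contain its ramified primes. These theta series are bounded, because the Weil representation at $v \neq p$ is defined over $\overline{\Z}[1/v]$.

The base change $\pi_{K}$ is cuspidal by (Im). By \cite{Mok15} it descends to a cuspidal representation $\Pi$ of $G(\A)$ generated by holomorphic forms of weight $(\underline{k}; \underline{k})$, where $\underline{k} = (\lambda_{i} + n)_{i}$.

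By \cite{Mok15} and \cite{Car12, Car14}, holomorphic cuspidal eigenforms of regular weight have semisimple representations of $G_{K}$. These are unramified wherever the form and $K$ are. At $p$ they have the Hodge--Tate weights given by the infinitesimal character, and they become semistable over a field which depends only on the level at $p$. For such a form $\phi$ on $G$, let $\rho_{\phi}$ be the representation whose $L$-function is the standard $L$-function of $\phi$ twisted by $\mu^{-1}$. If the weights of $\phi$ are large in terms of $n$, then $\rho = \rho_{\phi}$ has the following properties, the last by unitarity.
\begin{itemize}
\item[(R)] $\rho$ is semisimple of dimension $2n$ and $\rho^{c} \cong \rho^{*}$. It is Hodge--Tate, with all weights of absolute value greater than $n$. At almost all split primes $v$, its Frobenius eigenvalues have complex absolute values between $v^{-n}$ and $v^{n}$.
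\end{itemize}

Let $j_{0}$ be an integer which is sufficiently large in terms of $n$. Throughout \S\ref{sec:eis} and \S\ref{sec:cong} we fix $x = \eps^{j}\theta$ with $\theta$ ramified and $j_{0} \leq j < \lambda_{n}$. All series and Euler products below then converge absolutely. \textit{All bounds may depend on $x$.} We view $\theta\chi$ as a character of $K$ through the norm, and put
$$
\zeta_{i}(\chi) = L^{SQ}(\theta^{2}\chi^{2}\eta^{i}, 2j + 2n - i), \qquad Z_{\pi}(\chi) = L^{SQ}(\pi_{K} \otimes \theta\chi, j + \tfrac{1}{2}), \qquad Z_{\rho}(\chi) = L^{SQ}(\rho \otimes \theta\chi, j).
$$
The $\zeta_{i}$ with $i \leq 2n+1$ are bounded. Indeed, by parity their coefficients are combinations of the sums $\sum_{m \in b + N\Z} m^{-k}$. Such a sum is $(2\pi i/N)^{k}$ times a fixed polynomial in $(1 - e^{2\pi i b/N})^{-1}$, and the $p$-part of $N$ is fixed.

\subsection{The pullback formula}

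\begin{definition}
Let $e \in \{0, 1\}$, and let $\phi$ be a cuspidal eigenform on $G$ of weight $(\underline{k} - e; \underline{k})$, spherical outside $S$. Let $U_{0} \subset U(\Q_{S})$ be a small open compact subgroup. Let $f_{\chi}$ be the vector in the unnormalised induction from $P(\A_{f})$ to $G'(\A_{f})$ of
$$
\Xi = \theta\chi\mu^{-e} |\cdot|_{K}^{j + n - e/2}
$$
and the representation generated by $\phi$, defined as follows. It is spherical outside $S \cup Q$. At $S \cup Q$ it is supported on $Pw \cdot U_{0}\prod_{q \in Q} U(\Z_{q})$, and $f_{\chi}(wu) = \phi$ for $u$ in the latter group. We write $E_{\chi}(\phi)$ for the associated holomorphic Klingen Eisenstein series, of weight $(\underline{k} - e, j + n - e; \underline{k}, j + n)$.
\end{definition}

The constant term of $E_{\chi}(\phi)$ along $P$ is $f_{\chi}$; see \cite{Har84}.

\begin{proposition} \label{prop:pullback}
Suppose that $U_{0}$ is small enough. If $e = 0$ and $\phi \in \Pi$, then $Z_{\pi}\zeta_{2n}E(\phi)$ is bounded. If $e = 1$, then $Z_{\rho_{\phi}}\zeta_{2n+1}E(\phi)$ and $Z_{\rho_{\phi}}$ are bounded.
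\end{proposition}

\begin{proof}
Embed $G' \times G$ in $\mathrm{U}_{2n+1}$, and let $\gamma_{0}$ represent its open orbit on the Siegel flag variety. Let $\cF$ be a section of the representation induced from the character $\Xi \circ \det$ of the Siegel parabolic. The pullback formula \cite[\S22]{Shi97} says that integrating the Eisenstein series of $\cF$ against a cusp form $\phi'$ in the second variable gives the Klingen Eisenstein series of
\begin{equation} \label{eq:pull}
g' \mapsto \int_{G(\A)} \cF(\gamma_{0}(g', g)) \, \Xi(\det g)^{-1} \, g\phi' \, dg .
\end{equation}
We choose $\cF$ as follows.

Outside $S \cup Q$ it is spherical. These places contribute $Z/\prod_{i = e}^{2n - 1 + e} \zeta_{i}$ to \eqref{eq:pull}, where $Z$ is $Z_{\pi}$ or $Z_{\rho_{\phi}}$.

The map $(u, g) \mapsto \gamma_{0}(wu, g)$ is an open immersion of $U \times G$ into the flag variety. At $S \cup Q$ we take $\cF$ supported on its image. At $q \in Q$ it pulls back to the indicator function of $U(\Z_{q}) \times G(\Z_{q})$. At $S$ it pulls back to that of $U_{0} \times g_{0}K_{0}$, where $g_{0}$ is the long Weyl element and $K_{0}$ is a small open compact subgroup. With $\phi' = g_{0}^{-1}\phi$, these places contribute a fixed non-zero multiple of $f_{\chi}$. The Lagrangian attached to $(w, g_{0})$ is transverse to the standard one, so $\cF_{p}$ is supported in the big Siegel cell.

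At infinity we start from the section of scalar weight $(j + n - e; j + n)$, and put $\kappa = 2j + 2n - e$. We apply the differential operator with constant coefficients which produces holomorphic forms on $G' \times G$ with the weights of $E(\phi)$ and $\phi$; see \cite{Tak24}. The local integral is a multiple of the holomorphic section, and the multiple is non-zero. Indeed, $\cF_{\infty}$ is the Siegel--Weil section for the compact group $\mathrm{U}(\kappa)$ attached to the pluriharmonic polynomials of highest weight $(\lambda_{i} - j; \lambda_{i} - j)$. By \cite{KV78} the kernel of \eqref{eq:pull} at $g' = 1$ is then a non-zero matrix coefficient of the discrete series dual to that of $\phi$, and Schur orthogonality applies.

Multiply the scalar Eisenstein series by $\prod_{i = e}^{2n + e} \zeta_{i}$. By the support condition at $p$, its Fourier coefficient of index $\beta$ at any $g \in \mathrm{U}_{2n+1}(\A_{f}^{p})$ is a product of local integrals.
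\begin{itemize}
\item At infinity we get a constant times $\det(\beta)^{\kappa - 2n - 1}$ if $\beta > 0$, and zero otherwise.
\item At $p$ we get the Fourier transform of a fixed Schwartz function. This also confines $\beta$ to a $p$-adic lattice.
\item At the other places $v$ of $S \cup Q$ the integral stabilises on a compact subgroup \cite{Kar79}, so it lies in $\overline{\Z}[1/v][\Delta]$.
\item At the remaining places $v$, the normalised integral is a Laurent polynomial in $\chi(v)$ over $\overline{\Z}[1/v]$, by \cite[\S13]{Shi97} and the Iwasawa decomposition.
\end{itemize}
So the normalised series is bounded, and it remains so after differentiation and restriction.

In the second variable the restriction has a weight and a level which are independent of $Q$. On that finite-dimensional space, the pairing with $\phi'$ is a fixed linear combination of finitely many Fourier coefficients at elements of $G(\A_{f}^{p})$, by weak approximation. Hence $Z\zeta_{2n + e}E(\phi)$ is bounded. The same argument for $G \times G \subset \mathrm{U}_{2n}$ shows that $Z$ is bounded.
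\end{proof}

\subsection{A Fourier--Jacobi period}

For a non-trivial character $\psi$ of the centre of $U$, let $\omega$ be the Weil representation of $U \rtimes G$, with theta series $\vartheta_{\Psi}$. For a holomorphic form $A$ on $G'$, a coordinate $A_{\nu}$ of $A$, and a cusp form $\tau$ on $G$, put
$$
B(g) = \int_{[U]} A_{\nu}(ug) \overline{\vartheta_{\Psi}(ug)} \, du, \qquad \FJ(A) = \int_{[G]} B(g) \overline{\tau(g)} \, dg .
$$

\begin{proposition} \label{prop:FJ}
There are $\phi \in \Pi$ and data $\psi, \Psi, \nu, \tau$, depending on $j$ but not on $\theta$, with the following properties. The form $\tau$ is a holomorphic cuspidal eigenform, and $\rho_{\tau}$ satisfies (R). For $S$ large and $U_{0}$ small we have
$$
\FJ(E(\phi)) = c \, \frac{Z_{\rho_{\tau}}}{Z_{\pi} \, \zeta_{2n}},
$$
where $c \neq 0$ is independent of $Q$ and $\chi$. If a scalar multiple of the family $E(\phi)$ is bounded, then so is its image under $\FJ$. In particular $Z_{\rho_{\tau}}$ is bounded.
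\end{proposition}

\begin{proof}
Write $f$ for $f_{\chi}$ together with the coordinate $\nu$ of its archimedean component. Because of the support at $p$, only the open Bruhat cell contributes to $E$ on $U(\A)G(\A)$. Unfolding gives
\begin{equation} \label{eq:unfold}
B(g) = \int_{U(\A)} f(wu)(g) \, \overline{\vartheta_{\omega(u)\Psi}(g)} \, du .
\end{equation}

We first find the data. Take any non-zero $\phi$, with $\theta = 1$ and $Q = \emptyset$. Suppose that all non-trivial Fourier--Jacobi coefficients of $E$ vanished on $U(\A)G(\A)$. Then for $g \in G(\A_{f})$ the function $E(\cdot, g)$ would equal its constant term $f(g) = 0$. Strong approximation would give $E = 0$, which is false.

So some coefficient is a non-zero vector-valued Jacobi form. Its first non-zero graded component has a theta decomposition. Hence there are $\psi, \Psi, \nu$ for which $B$ is a coordinate of a non-zero holomorphic form, all of whose weights are at least $j + n - 1$. The integral $\int |f(wu)(g)| \, du$ is square-integrable on $[G]$, and $\sup_{u} |\vartheta_{\Psi}(gu)|$ has moderate growth with an exponent depending only on $n$. A non-cuspidal holomorphic form with such weights grows faster than \eqref{eq:unfold} allows, as $j \geq j_{0}$. So $B$ is cuspidal, and it pairs non-trivially with an eigenform $\tau$.

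Pairing with $\tau$ and integrating over $U(\R)$ in \eqref{eq:unfold} defines a $G(\A_{f})$-invariant form $\mathcal{B}$ on $\Pi_{f} \otimes \overline{\omega}_{f} \otimes \overline{\tau}_{f}$, which is therefore non-zero. We choose $\phi$, $\Psi_{f}$ and $\tau$ afresh as pure tensors on which $\mathcal{B}$ is non-zero. We take $S$ to contain all places where the data ramify, and $U_{0}$ to fix $\Psi_{S}$.

It remains to compute the local integrals
$$
J_{v} = \int_{U(\Q_{v})} f_{v}(wu) \otimes \overline{\omega(u)\Psi_{v}} \, du .
$$
At $S$ we get $\mathrm{vol}(U_{0}) \, \phi_{S} \otimes \overline{\Psi}_{S}$, and at $q \in Q$ we get $\phi_{q} \otimes \overline{\Psi}_{q}$. At any other place we write $f_{v}$ as the integral \eqref{eq:pull} of the spherical section, divided by $Z_{\pi, v}/\prod_{i = 0}^{2n - 1} \zeta_{i, v}$. For $g \in G(\Q_{v})$ the function $u \mapsto \cF_{v}(\gamma_{0}(wu, g))$ is left invariant under $gU(\Z_{v})g^{-1}$. The vectors of $\omega$ fixed by this group are the multiples of $\omega(g)\Psi_{v}$, so
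$$
\int \cF_{v}(\gamma_{0}(wu, g)) \, \overline{\omega(u)\Psi_{v}} \, du = k(g) \, \overline{\omega(g)\Psi_{v}}, \qquad k(g) = \int \cF_{v}(\gamma_{0}(wu, g)) \, \overline{\langle \omega(u)\Psi_{v}, \omega(g)\Psi_{v} \rangle} \, du .
$$
The last integral is the local Fourier--Jacobi coefficient of $\cF_{v}$. By \cite[\S3]{Ike94} this coefficient is a spherical Siegel section on $\mathrm{U}_{2n}$ for the character $\Xi\mu^{-1}|\cdot|_{K}^{-1/2}$. Its value at $1$ is an integral over the centre of $U$, equal to $\zeta_{0, v}^{-1}$. Thus $\zeta_{0, v}k$ is the unramified doubling kernel for $e = 1$. By invariance of $\mathcal{B}$ we may let it act on $\tau$, where it gives $Z_{\rho_{\tau}, v}/\prod_{i = 1}^{2n} \zeta_{i, v}$. The place $v$ therefore contributes
$$
\frac{\prod_{i = 0}^{2n - 1} \zeta_{i, v}}{Z_{\pi, v}} \cdot \frac{1}{\zeta_{0, v}} \cdot \frac{Z_{\rho_{\tau}, v}}{\prod_{i = 1}^{2n} \zeta_{i, v}} = \frac{Z_{\rho_{\tau}, v}}{Z_{\pi, v} \, \zeta_{2n, v}} .
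$$

Finally, $E_{\chi}(\phi)$ is fixed by an open compact subgroup of $(U \rtimes G)(\A_{f})$ which is independent of $Q$. On such forms $\FJ$ factors through a fixed finite-dimensional space of Jacobi forms. It is thus a fixed linear combination of finitely many Fourier coefficients at elements of $G(\A_{f}^{p})$, and so it preserves boundedness. The last assertion follows from Proposition \ref{prop:pullback}.
\end{proof}

\subsection{Lifting the constant term}

We need a second family with the same constant term as $E(\phi)$ and with unrelated denominators. We obtain it by multiplying by theta series.

\begin{lemma} \label{lem:theta}
Every holomorphic cusp form on $G$ of weight $(\underline{k}; \underline{k})$ is a finite sum $\sum \vartheta_{i}\phi_{i}$, where the $\vartheta_{i}$ are theta series of weight $(1; 0)$ and the $\phi_{i}$ are cuspidal eigenforms, of some level.
\end{lemma}

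\begin{proof}
The span of the products is $G(\A_{f})$-stable, so it suffices to show that a cusp form $\phi$ orthogonal to it vanishes on the identity component. We use the bounded realisation of the symmetric domain centred at an arbitrary point. Let $\xi$ be a constant vector. Its Poincar\'e series of weight $(\underline{k} - 1; \underline{k})$, for a congruence subgroup fixing $\phi$ and $\vartheta$, is a cusp form. Unfolding shows that $\int \langle \phi, \vartheta\xi \rangle = 0$, where the integral is over the whole domain.

The space of theta series is stable under $G(\Q)$. By real approximation and dominated convergence, the integral vanishes for every translate of $\vartheta$ by $\mathrm{SU}(n, n)(\R)$. Choose a translate which is non-zero at the centre, and average it over rotations. This replaces it by a non-zero constant, and the integral becomes a non-zero multiple of $\langle \phi(0), \xi \rangle$. So $\phi(0) = 0$.
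\end{proof}

Apply this to the form $\phi$ of Proposition \ref{prop:FJ}. Let $\mathcal{R}_{j}$ be the list consisting of $\rho_{\tau}$ and the $\rho_{\phi_{i}}$, and let $\mathcal{R}$ be the union of the $\mathcal{R}_{j}$ over $j_{0} \leq j < \lambda_{n}$. This is a finite set of representations satisfying (R). We now fix $S$ so large that all these data are unramified outside it.

Choose theta series $\Theta_{i}$ on $G'$, spherical outside $S$, whose constant terms at $w$ are the $\vartheta_{i}$. Shrink $U_{0}$ so that it fixes them, and put
$$
\tilde{E}_{\chi} = \sum_{i} \Theta_{i} \, E_{\chi}(\phi_{i}).
$$
The constant terms of $\tilde{E}_{\chi}$ and $E_{\chi}(\phi)$ transform in the same way under $P(\A_{f})$, have the same support and agree at the points $wu$. Hence
\begin{equation} \label{eq:cusp}
\tilde{E}_{\chi} - E_{\chi}(\phi) \text{ is a cusp form.}
\end{equation}
By Proposition \ref{prop:pullback}, the family $\zeta_{2n+1} \prod_{i} Z_{\rho_{\phi_{i}}} \cdot \tilde{E}$ is bounded.

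\section{Congruences and classes in Galois cohomology} \label{sec:cong}

In this section $c$ denotes an integer which may depend on $x$ and $|Q|$, and which may increase from line to line.

\subsection{The local condition at $p$}

Fix a finite extension $K'/\Qp$ and a bounded interval. Call a finite $G_{\Qp}$-module \textit{admissible} if it is a subquotient of a lattice in a representation which is semistable over $K'$ with weights in that interval.

\begin{lemma} \label{lem:local}
Let $T_{1}, T_{2}$ be lattices in two such representations, and put $T' = \mathrm{Hom}(T_{2}, T_{1})$. Let $H_{\mathrm{adm}} \subset H^{1}(\Qp, T' \otimes L/\cO)$ consist of the classes which come from admissible extensions of $T_{2}/p^{k}$ by $T_{1}/p^{k}$ for some $k$. Then $p^{c}H_{\mathrm{adm}}$ lies in the image of $H^{1}_{g}(\Qp, T'[1/p])$ for some $c$.
\end{lemma}

\begin{proof}
Admissibility is stable under sums and subquotients, so $H_{\mathrm{adm}}$ is a submodule. It is cofinitely generated, so its maximal divisible submodule has finite index. An element of its Tate module is an extension of $T_{2}$ by $T_{1}$ all of whose finite quotients are admissible. By Liu's theorem \cite{Liu07} such an extension is semistable over $K'$, hence de Rham.
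\end{proof}

\subsection{The Eisenstein ideal}

Put $A = \cO[\Delta]$, and let $A^{\vee}$ be its Pontryagin dual. The Hecke eigenvalues of $E_{\chi}(\phi)$ are those of $\rho_{1} \oplus \rho_{2} \oplus \rho_{3}$ restricted to $G_{K}$, where
$$
\rho_{1} = \eps x^{-1}\chi^{-1}, \qquad \rho_{2} = V, \qquad \rho_{3} = x\chi .
$$
Thus $\mathrm{Hom}(\rho_{2}, \rho_{1}) = V \otimes x^{-1}\chi^{-1}$ and $\mathrm{Hom}(\rho_{3}, \rho_{1}) = \eps x^{-2}\chi^{-2}$. Let $\Sel_{\mathrm{str}}$ be the group of classes in $H^{1}(G_{K, S \cup Q}, A^{\vee}(\eps x^{-2}\chi^{-2}))$ which are trivial at the places above $p$.

\begin{proposition} \label{prop:ribet}
Let $z \in A$ annihilate $\Sel_{\mathrm{str}}$. There is a Hecke operator away from $S \cup Q$, with coefficients in $A$, which kills the cusp forms \eqref{eq:cusp} and acts on $E(\phi)$ by $p^{c}z^{c}\cD_{Q}(x)\cD^{\eta}_{Q}(x)$.
\end{proposition}

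\begin{proof}
Consider the Hecke algebra over $A$ at the split primes outside $S \cup Q$. Let $\TT$ be its image on the $A$-valued cusp forms with the weight and level of \eqref{eq:cusp}, localised at the Eisenstein maximal ideal. This ring is reduced and finite flat over $\cO$, and the level at $p$ is independent of $Q$. Let $I \subset \TT$ be the image of the annihilator of $E(\phi)$, so that $\TT/I$ is a quotient of $A$. We must show that the stated element vanishes in $\TT/I$.

The reductions of the $\rho_{i}$ are absolutely irreducible, and they are distinct because $\overline{\rho}_{1}/\overline{\rho}_{3}$ is an odd power of $\overline{\eps}$. By \cite[\S\S1.4--1.5]{BC09}, the faithful quotient of $\TT[G_{K}]$ for the pseudocharacter is a generalised matrix algebra $(A_{ik})_{1 \leq i, k \leq 3}$. The $A_{ik}$ are fractional ideals, and $A_{ik}A_{ki} \subset I$ for $i \neq k$. Their numbers of generators are bounded in terms of the dimensions of the groups $\mathrm{Ext}^{1}(\overline{\rho}_{k}, \overline{\rho}_{i})$, hence by some $c$. Put
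$$
N_{12} = A_{12}/(IA_{12} + A_{13}A_{32}), \qquad N_{13} = A_{13}/(IA_{13} + A_{12}A_{23}).
$$
The matrix entries define injections
$$
N_{1k}^{\vee} = \mathrm{Hom}_{A}(N_{1k}, A^{\vee}) \hookrightarrow H^{1}(G_{K, S \cup Q}, \mathrm{Hom}(\rho_{k}, \rho_{1}) \otimes_{A} A^{\vee}).
$$
The corresponding extensions are obtained from the $k$th column of the algebra by taking a quotient, a pushout and a pullback. That column is a lattice in a sum of constituents of Galois representations of cusp forms. So the extensions are admissible at $p$, for a field and an interval independent of $Q$. Locally at $p$ the module $A^{\vee}$ is a sum of copies of $L/\cO$, so Lemma \ref{lem:local} applies with a uniform constant.

For $k = 3$ the group $H^{1}_{g}$ vanishes, since $\eps x^{-2}$ has negative Hodge--Tate weight. So $p^{c}z$ kills $N_{13}$. For $k = 2$ we use \eqref{eq:panch} and Shapiro's lemma. They show that $p^{c}N_{12}^{\vee}$ embeds in the kernel, on copies of $A^{\vee}$, of the matrices defining $\cD_{Q}(x)$ and $\cD^{\eta}_{Q}(x)$, after these are scaled to be integral. So the Fitting ideal of $p^{c}N_{12}$ contains a bounded power of $p$ times $\cD_{Q}(x)\cD^{\eta}_{Q}(x)$.

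We divide the eigensystems of $\TT$ into three sets and treat each quotient of $\TT$ separately. The product of the three operators obtained is the one required.

\textit{Eigensystems with $A_{12} \neq 0$.} We have
$$
p^{c}z \, A_{13}A_{32} \subset IA_{12} + A_{12}A_{23}A_{32} = IA_{12}.
$$
So multiplication by $p^{c}z$ on $A_{12}/IA_{12}$ factors through $N_{12}$. As the number of generators is bounded, the Fitting ideal of $A_{12}/IA_{12}$ contains $p^{c}z^{c}\cD_{Q}(x)\cD^{\eta}_{Q}(x)$. Over this quotient of $\TT$ the module $A_{12}$ is faithful, so its Fitting ideal is zero. The element therefore vanishes modulo $I$.

\textit{Eigensystems with $A_{12} = 0$ and $A_{13} \neq 0$.} Here $A_{13}$ is faithful and $A_{13}/IA_{13}$ is a quotient of $N_{13}$. So $p^{c}z^{c}$ vanishes modulo $I$.

\textit{Eigensystems with $A_{12} = A_{13} = 0$.} Here the upper left entry is a character $\nu$ congruent to $\rho_{1}$ modulo $I$. At no eigensystem can $\nu$ have weight $1 - j$ at both places above $p$. Otherwise it would be $\eps^{1 - j}$ up to finite order, whereas by unitarity the Frobenius eigenvalues at $v$ have absolute values between $v^{-n-1}$ and $v^{n+1}$. At each place above $p$, fix $g$ in the inertia group of $K'$ with $\eps(g)$ of infinite order. Form the product of the $\nu(g) - \eps(g)^{b}$, over both places and all Hodge--Tate weights $b \neq 1 - j$. It is zero, and modulo $I$ it is a fixed non-zero constant. So $p^{c}$ vanishes modulo $I$.
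\end{proof}

\begin{corollary} \label{cor:slice}
For each tame level let $z$ annihilate $\Sel_{\mathrm{str}}$. Then the following collection is bounded:
$$
z^{c} \, \zeta_{2n+1} \prod_{\rho \in \mathcal{R}_{j}} Z_{\rho} \cdot \frac{\cD_{Q}(x) \, \cD^{\eta}_{Q}(x)}{Z_{\pi}} .
$$
\end{corollary}

\begin{proof}
Apply the operator of Proposition \ref{prop:ribet} to the bounded family $\zeta_{2n+1}\prod_{i} Z_{\rho_{\phi_{i}}} \cdot \tilde{E}$. By \eqref{eq:cusp} the result is a bounded scalar multiple of $E(\phi)$. Now apply $\FJ$, use Proposition \ref{prop:FJ}, and multiply by $\zeta_{2n}$.
\end{proof}

\section{The derivative formula} \label{sec:deriv}

\begin{definition}
We say that $\Phi$ satisfies the \textit{derivative formula} for $\sigma_{1}, \ldots, \sigma_{r} \in G_{F}$ if there are a set $\bQ$ of $r$ ultraprimes whose Frobenius elements have standard parts $\sigma_{i}$, and a unit $u$ of the Iwasawa algebra over $\cO_{\mathfrak{C}}$, such that
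\begin{equation} \label{eq:MT}
\cL \cdot \partial\cD_{\bQ} = u \, \cD \cdot \partial\cL_{\bQ}.
\end{equation}
\end{definition}

Enlarging $S$, or changing the basis of $H^{1}_{\Iw}(D^{-})$, multiplies $\cD$ and $\cD_{\bQ}$ by the same non-zero function and does not affect \eqref{eq:MT}.

\begin{theorem} \label{thm:deriv}
Assume (Im), and suppose that $\lambda_{n} > j_{0} + h + 2nh^{+}$. Let $\sigma_{1}, \ldots, \sigma_{r} \in G_{F} \smallsetminus G_{K}$ all act on $V$ by the same unipotent element. Then $\Phi$ satisfies the derivative formula for the $\sigma_{i}$.
\end{theorem}

At such primes the auxiliary factors in Corollary \ref{cor:slice} may vanish too. We therefore introduce extra variables, move to a nearby point where only the Euler factors of $V$ vanish, and return by continuity. In this section a \textit{good point} is a character $x = \eps^{j}\theta \in \cW$ with $j_{0} \leq j < \lambda_{n}$ and $\theta$ ramified.

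\subsection{Extra variables}

\begin{lemma} \label{lem:M}
There is a set $\bM = \{\bm_{1}, \bm_{2}, \ldots\}$ of ultraprimes, with variables $t = (t_{1}, t_{2}, \ldots)$, such that:
\begin{enumerate}
\item no $V(\sigma_{\bm})$ has the eigenvalue $1$;
\item at every good point, the limits of $\zeta_{2n+1}$ and of the $Z_{\rho}$ for $\rho \in \mathcal{R}_{j}$ are non-zero power series in $t$;
\item at almost every good point $x$, the Selmer group of $\eps x^{-2}\chi_{t}^{-2}$ over $K$ which is strict at $p$ vanishes for all $t$ outside the zero set of a non-zero power series;
\item $\cD^{\eta}_{\bM}(x, t)$ is not identically zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that $\bm$ is \textit{linked} to $\bm'$ if $\ell_{\bm'}(\sigma_{\bm}) \neq 0$. In that case every Euler factor at $\bm$ is a non-zero function of the variable of $\bm'$, since it is a polynomial in $\chi_{t}(\sigma_{\bm})^{\pm 1}$ with constant term $1$. So each non-vanishing statement in (2)--(4) persists when we add a prime linked to an earlier one.

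By Lemma \ref{lem:A1}, choose $\bm_{1}$ split in $K$ such that $\sigma_{\bm_{1}}$ has no eigenvalue $1$ on $V$ or on any $\rho \in \mathcal{R}$. For the set $\{\bm_{1}\}$, the value of $Z_{\rho}$ at $t_{1} = 0$ is a non-zero Euler factor times a convergent Euler product. Next choose $\bm_{2}$ inert in $K$ and satisfying (1), such that neither of $m_{1,a}$ and $m_{2,a}$ is a $p$th power modulo the other. These are independent Chebotarev conditions. For the set $\{\bm_{2}\}$, the Euler factor of $\zeta_{2n+1}$ at $t_{2} = 0$ is $1 - \eta(\sigma_{\bm_{2}}) = 2$. The two primes are linked to each other, so (2) holds.

For (3), fix a good point $x$ and take $t = (p, \ldots, p)$. Apply Lemma \ref{lem:primes} to $M = \eps x^{-2}\chi_{t}^{-2}$, with the strict condition at $p$. The local cohomology at $S \smallsetminus \{p\}$ vanishes, so $\dim \Sel \leq \dim \Sel^{*}$. We take $\bH$ to be the common kernel in $\bG_{KF}$ of the $\ell_{\bm}$ chosen so far; the group $\bG_{KF}/\bH$ is central and acts non-trivially on $M$. We take $\sigma \in \bG_{KF}$ with $\ell_{\bm_{1}}(\sigma) = 1$, $\ell_{\bm_{2}}(\sigma) = -1$ and all other $\ell_{\bm}(\sigma) = 0$. Multiplying the new Frobenius elements by elements of $G_{\Q}''$ changes neither characters nor cocycles, so we can keep (1). Repeat this for $M \otimes \eta$. The first differential of the strict Selmer complex over $K$, taken over $\Lambda[[t]]$, now has a non-zero maximal minor. It vanishes identically in $t$ for only finitely many $x$, which gives (3).

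For (4), choose $\sigma \in \bG_{KF}$ with $V(\sigma)$ regular semisimple and close to $1$, with $\ell_{\bm_{1}}(\sigma) = 1$ and with all other $\ell_{\bm}(\sigma) = 0$. Its eigenvalues differ from $1$; let $\alpha$ be one of them. Apply Lemma \ref{lem:primes} to $V \otimes \eta x^{-1}\chi_{t}^{-1}$ at $t = (\alpha - 1, p, \ldots, p)$. Here $\bH$ is the common kernel in $\bG_{KF}$ of $V$ and the $\ell_{\bm}$, and (Im) supplies the central element.
\end{proof}

\subsection{Proof of Theorem \ref{thm:deriv}}

By Lemma \ref{lem:A2} there are $\gamma \in G_{KF}$ arbitrarily close to $1$ with the following property. The element $V(\sigma_{i}\gamma)$, which is independent of $i$, has an eigenvalue $\alpha \neq 1$ such that $\alpha^{\pm 2}$ is not an eigenvalue of any $\rho((\sigma_{i}\gamma)^{2})$ with $\rho \in \mathcal{R}$. All eigenvalues of $V(\sigma_{i}\gamma)$ are close to $1$.

Choose $b_{0} \in \Zp$ and small $t_{2}, t_{3}, \ldots \in \Zp$, and define $t_{1}$ by $(1 + t_{1})(1 + t_{2})^{b_{0}} = \alpha$. Lemma \ref{lem:M} involves countably many non-zero power series. By Baire's theorem we can arrange that none of them vanishes at $t$, and that $\cD^{\eta}_{\bM}(\cdot, t) \neq 0$. Let $\bQ$ consist of $r$ ultraprimes whose Frobenius elements have standard parts $\sigma_{i}\gamma$, and on which $(\ell_{\bm_{1}}, \ell_{\bm_{2}}, \ldots)$ takes the value $(1, b_{0}, 0, \ldots)$. Then $\chi_{t}(\sigma_{\bq}) = \alpha$ for $\bq \in \bQ$.

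Let $b$ be the point $(t, y = 0)$. For $\bq \in \bQ$ the Euler factor $P_{\bq}$ vanishes at $b$, but not identically on $y = 0$. The Euler factors at $\bq$ of $V \otimes \eta$ and of the $Z_{\rho}$ do not vanish at $b$. Those of the characters in Lemma \ref{lem:M} are of the form $1 \pm \alpha^{\pm 2}$, so they do not vanish either.

Let $x$ be a good point, not one of the finitely many exceptions in Lemma \ref{lem:M}(3), with $\cD^{\eta}_{\bM}(x, t) \neq 0$ and $e(x) \neq 0$. A maximal minor of the first differential of the strict Selmer complex annihilates $\Sel_{\mathrm{str}}$. So we can choose $z$ in Corollary \ref{cor:slice} with a limit which is non-zero at $b$. Take the limit of the corollary along $\bM \cup \bQ$. The factors $z$, $\zeta_{2n+1}$, $Z_{\rho}$ and $\cD^{\eta}$ are units at $b$. Moreover
$$
Z_{\pi} = L^{SQ}(\pi \otimes \theta\chi, j + \tfrac{1}{2}) \, L^{SQ}(\pi \otimes \eta\theta\chi, j + \tfrac{1}{2}),
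$$
and the second factor is bounded by Proposition \ref{prop:an} for $\pi \otimes \eta$. It follows that
\begin{equation} \label{eq:divides}
\cD_{\bM \cup \bQ}(x, \cdot) = \xi \cdot \cL_{\bM \cup \bQ}(x, \cdot)
\end{equation}
for a function $\xi$ which is analytic near $b$.

We use \eqref{eq:divides} twice. By Lemma \ref{lem:order}, comparing coefficients of $y_{1} \cdots y_{r}$ at $b$ gives
$$
\partial\cD_{\bM \cup \bQ}(x, t) = \xi(b) \, \partial\cL_{\bM \cup \bQ}(x, t).
$$
Restricting to $y = 0$ and cancelling $\prod P_{\bq}$ by \eqref{eq:euler} gives
$$
u(x, t) \, \cD_{\bM}(x, t) = \xi(b) \, \cL_{\bM}(x, t),
$$
where $u$ is a unit of $\Lambda[[t]]$ which does not depend on the point. Hence
\begin{equation} \label{eq:MTt}
\cL_{\bM}(x, t) \, \partial\cD_{\bM \cup \bQ}(x, t) = u(x, t) \, \cD_{\bM}(x, t) \, \partial\cL_{\bM \cup \bQ}(x, t).
\end{equation}
If $e(x) = 0$, both sides of \eqref{eq:MTt} vanish.

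Now let $x$ vary. Multiply the difference of the two sides by $\cD^{\eta}_{\bM}(x, t)$ and by the functions $\delta$ of Lemma \ref{lem:growth} for $\pi$ and $\pi \otimes \eta$. The result has order $h + 2nh^{+}$ and vanishes at almost all good points. These involve $\lambda_{n} - j_{0}$ values of $j$, so the function is zero. Thus \eqref{eq:MTt} holds on all of $\cW$.

Finally let $\gamma \to 1$ and $t \to 0$. The diagonal argument of Remark \ref{rem:diag} gives \eqref{eq:MTt} at $t = 0$, for new sets $\bM$ and $\bQ$. The standard parts for $\bM$ are unchanged, and those for $\bQ$ are the $\sigma_{i}$. By \eqref{eq:euler} and Lemma \ref{lem:order}, removing $\bM$ divides both sides by $\prod_{\bm} \det(1 - V(\sigma_{\bm}))^{2}$ and changes the unit. This product is non-zero, so we obtain \eqref{eq:MT}. \qed

\section{Variation in Coleman families} \label{sec:fam}

We now assume the hypotheses of Theorem \ref{thm:main}, and take $\Phi = \Phi_{\tilde{\pi}}$.

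\subsection{Approximation by large weights}

Consider the line through the weight of $\pi$ in the direction $(1, \ldots, 1, -1, \ldots, -1)$. Let $\Omega$ be a small disc in it, with a coordinate $s$ vanishing at $\pi$. The next lemma adapts \cite[Theorem B]{BDW21}, where the weight is assumed regular.

\begin{lemma} \label{lem:family}
After shrinking $\Omega$ and rescaling $s$, there is an overconvergent eigenclass over $\Omega$ specialising to $\Phi$, and a Galois representation $\bV$ over $\cO[[s]]$ specialising to $T$. The $(\varphi, \Gamma)$-module of $\bV$ has a quotient $\mathbf{D}^{-}$ of rank $n$ specialising to $D^{-}$. At a sequence of points $s_{k} \to 0$ with $\lambda_{n} \to \infty$, these objects specialise to those of symplectic cuspidal representations $\pi_{k}$. The $\pi_{k}$ are unramified at $p$, satisfy (Im), and have regular refinements with the same $h$ and $h^{+}$ as $\tilde{\pi}$.
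\end{lemma}

\begin{proof}
We work at the new level away from $p$, with the sign determined by $\cW$, in the top degree of cuspidal cohomology. The generalised eigenspace of $\tilde{\pi}$ is a line, and it vanishes in higher degrees. By the control theorem, the localised overconvergent cohomology over $\Omega$ is cyclic over the local ring at $s = 0$. The class $\Phi$ is obtained from the new class by a Hecke operator away from $p$. Composing this operator with evaluation gives a map to a torsion-free module, which is non-zero because $L_{p}(\tilde{\pi}) \neq 0$. So the cyclic module is free, and we get the eigenclass over $\Omega$.

Its slope is constant near $0$, so its specialisations at large weights near $0$ are classical. By \cite{Fra98} and \cite{HLTT16} they have Galois representations, which are reducible unless the eigensystem is cuspidal. These are congruent to $V$, so the eigensystem belongs to a cuspidal $\pi_{k}$. The evaluation is non-zero and has order $h$, so it is non-zero at some critical character. Hence $\pi_{k}$ is symplectic, by \cite{FJ93}. The pseudocharacters interpolate and are residually absolutely irreducible, which gives $\bV$.

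For large weights the $n$ eigenvalues of $\varphi$ in the refinement have slopes far below the other $n$, by weak admissibility. For a generic representation with a parahoric fixed vector, monodromy can only join one of these two groups to the other. So $\pi_{k}$ is unramified at $p$, and its refinement is Lagrangian and regular.

At $0$ and at each $s_{k}$, the maps from $\wedge^{n}D^{\dagger}_{\mathrm{rig}}$ to $\wedge^{n}D^{-}$ form a line spanned by a surjection. By \cite[\S6.3]{KPX14} these surjections interpolate near $0$. The Pl\"ucker relations hold on a dense set, hence everywhere, and this gives $\mathbf{D}^{-}$.

Finally we check (Im). The logarithms of finitely many elements of $V(G_{\Q}'')$ span $\mathfrak{sp}_{2n}$, and this is an open condition. The map $\bV(G_{\Q}'') \to V(G_{\Q}'')$ has pro-$p$ kernel, so $-1$ lifts to an involution, which must be $-1$.
\end{proof}

\begin{lemma} \label{lem:unip}
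There is $\sigma \in G_{F} \smallsetminus G_{K}$ which is regular unipotent on $V$ and unipotent on $\bV_{s_{k}}$ for all large $k$.
\end{lemma}

\begin{proof}
The group $\Sp_{2n}(\Zp)$ is perfect, so we may assume that it lies in $V(G_{\Q}'')$. Let $\zeta$ generate $\mu_{p-1}$. The principal $\mathrm{SL}_{2}$ contains a subgroup $\Zp \rtimes \mu_{p-1}$ in which a regular unipotent element $g$ is conjugate to $g^{\zeta^{2}}$. This subgroup has $p$-cohomological dimension one, so it lifts to $\bV(G_{\Q}'')$.

For large $k$ the eigenvalues at $s_{k}$ of the lift of $g$ are close to $1$, and their logarithms are permuted by multiplication by $\zeta^{2}$. The order of $\zeta^{2}$ is $(p-1)/2 > 2n$, so the logarithms vanish. By the choice of $K$, some element of $G_{F} \smallsetminus G_{K}$ acts trivially on $\bV$. Multiply the lift by it.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

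Let $x_{0} \in \cW$. Apply Lemma \ref{lem:primes} to $M = V \otimes x_{0}^{-1}$, with the local conditions of \S\ref{sec:selmer} and $\bM = \emptyset$. We take $\sigma$ from Lemma \ref{lem:unip}, and take $\bH$ to be the kernel of $\bV$ in $\bG_{KF}$. All cocycles involved factor through the standard part. So we obtain $\sigma_{1}, \ldots, \sigma_{r} \in G_{F} \smallsetminus G_{K}$ with $\bV(\sigma_{i}) = \bV(\sigma)$, such that
\begin{equation} \label{eq:nonzero}
\partial\cD_{\bQ}/P_{S} \text{ is analytic and non-zero at } x_{0}
\end{equation}
for \textit{every} set $\bQ$ with these standard parts.

For large $k$, Theorem \ref{thm:deriv} gives the derivative formula for $\pi_{k}$ and the $\sigma_{i}$. We let $k \to \infty$. Take a small affinoid disc $B$ around $x_{0}$. By \cite{KPX14}, after shrinking $\Omega$ the cohomology of $\mathbf{D}^{-} \otimes x^{-1}$ over $\Omega \times B$ is free of rank $n$ in degree one, and commutes with specialisation. We can therefore define $\cD_{Q}$ on $\Omega \times B$ using $\bV$. Both $\cD_{Q}$ and $\cL_{Q}$ are bounded there uniformly in $Q$, so their specialisations at $s_{k}$ converge to those at $0$ uniformly in $Q$.

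The diagonal argument now gives a set $\bQ$ with standard parts $\sigma_{i}$ such that, on $B$,
$$
L_{p}(\tilde{\pi}) \cdot \frac{\partial\cD_{\bQ}}{P_{S}} = u \cdot \frac{\cD}{P_{S}} \cdot \partial\cL_{\bQ}.
$$
By \eqref{eq:nonzero} the left side is not identically zero, so $\cD \neq 0$. Since $\partial\cL_{\bQ}$ is analytic, we also get
$$
\mathrm{ord}_{x_{0}}(\cD/P_{S}) \leq \mathrm{ord}_{x_{0}} L_{p}(\tilde{\pi}).
$$
The point $x_{0}$ was arbitrary and $\cD/P_{S}$ is the determinant of the Selmer complex, so the theorem follows. \qed

\begin{corollary} \label{cor:BK}
Let $\pi$, $p$ and $\tilde{\pi}$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item Let $\theta$ have $p$-power conductor and let $|j| \leq \lambda_{n}$. If $L(\pi \otimes \theta, j + \frac{1}{2}) \neq 0$, then
$$
H^{1}_{f}(\Q, V(j) \otimes \theta) = H^{1}_{f}(\Q, V(-j) \otimes \theta^{-1}) = 0 .
$$
\item If $\lambda_{n} \geq 1$, then $V$ satisfies the weak Leopoldt conjecture over $\Q(\mu_{p^{\infty}})$.
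\end{enumerate}
\end{corollary}

\begin{proof}
In (1) the function $L_{p}(\tilde{\pi})$ is non-zero at $\eps^{j}\theta$, so the Selmer complex is acyclic there. By \eqref{eq:panch} and duality, its cohomology computes the two Bloch--Kato groups. In (2) we have $\cD \neq 0$ on every component, so the cokernel of $d : C^{1} \to C^{2}$ is torsion.
\end{proof}

\section{Application to $\GSp_{4}$} \label{sec:gsp4}

Let $\Pi$ now denote a cuspidal representation of $\GSp_{4}(\A)$ of general type, with trivial central character. We suppose that it is unramified at $p$ and is generated by a Siegel modular form of weight $(r_{1} + 3, r_{2} + 3)$, where $r_{1} \geq r_{2} \geq 0$. Order its Hecke parameters $\alpha, \beta, \gamma, \delta$ at $p$ by increasing valuation, with $\alpha\delta = \beta\gamma = p^{r_{1} + r_{2} + 3}$. Then $v_{p}(\alpha) \geq 0$ and $v_{p}(\alpha\beta) \geq r_{2} + 1$, and $\Pi$ is ordinary when both are equalities.

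\begin{theorem}
Suppose that $p \geq 11$ and that the image of the spin Galois representation $V$ of $\Pi$ contains a conjugate of $\Sp_{4}(\Zp)$. Suppose also that $\beta \neq \gamma$ and
$$
v_{p}(\alpha\beta) < r_{1} + 2 .
$$
Let $\tilde{\Pi}$ be the refinement given by $\{\alpha, \beta\}$. On every component on which the spin $p$-adic $L$-function $L_{p}(\tilde{\Pi})$ is non-zero, and so on every component if $r_{1} > r_{2}$, the module $\tilde{H}^{2}_{f}(\tilde{\Pi})$ is torsion and its characteristic ideal divides $L_{p}(\tilde{\Pi})$. The conclusions of Corollary \ref{cor:BK} hold for $V$.
\end{theorem}

\begin{proof}
By \cite{GT19}, $\Pi$ transfers to a symplectic cuspidal representation of $\GL_{4}$ with $2\lambda_{1} = r_{1} + r_{2}$ and $2\lambda_{2} = r_{1} - r_{2}$. The refinement has slope $v_{p}(\alpha\beta) - r_{2} - 1 < 2\lambda_{2} + 1$. The product $\alpha\beta$ differs from $\alpha\gamma$ by hypothesis, and from the other four products of two parameters by its valuation. So the refinement is regular, and Theorem \ref{thm:main} applies.
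\end{proof}

\begin{remark}
Neither Siegel nor Klingen ordinarity is assumed. The theorem does not show that the Lemma--Flach classes of \cite{Roc22} are non-zero; our proof bypasses them.
\end{remark}

\appendix
\section{Two lemmas on monodromy}

We assume (Im), and let $\mathcal{R}$ be a finite set of representations of $G_{K}$ satisfying (R).

\begin{lemma} \label{lem:A1}
Some element of $G_{KF}$ has no eigenvalue $1$ on $V$ or on any $\rho \in \mathcal{R}$.
\end{lemma}

\begin{proof}
Let $\mathcal{G} \supset \mathcal{G}_{0}$ be the identity components of the Zariski closures of $\rho(G_{K})$ and $\rho(G_{KF})$. The quotient $\mathcal{G}/\mathcal{G}_{0}$ is reductive and solvable, so it is a torus. Suppose that every element of $\mathcal{G}_{0}$ has the eigenvalue $1$. Then some weight $\nu$ of $\rho$ is trivial on a maximal torus of $\mathcal{G}_{0}$, and so is a character of $\mathcal{G}/\mathcal{G}_{0}$.

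This gives a Hodge--Tate character of an open subgroup of $G_{K}$, and $\nu(g)$ is an eigenvalue of $\rho(g)$ there. Conjugation acts on $\mathrm{Gal}(F/\Q(\mu_{p^{\infty}}))$ through $\eps$, so a power of $\nu$ factors through $\eps$. Hence $\nu = \eps^{b}$ on an open subgroup, where $b$ is a Hodge--Tate weight of $\rho$. The bound on Frobenius eigenvalues gives $|b| \leq n$, contrary to (R).

So for each $\rho$, and for $V$ by (Im), the required condition defines a non-empty open subset of the identity component of the Zariski closure of the joint image of $G_{KF}$. The intersection of these subsets meets the image.
\end{proof}

\begin{lemma} \label{lem:A2}
Let $\sigma_{1}, \ldots, \sigma_{r} \in G_{F} \smallsetminus G_{K}$ act on $V$ by the same unipotent element. There are $\gamma \in G_{KF}$ arbitrarily close to $1$ such that $V(\sigma_{i}\gamma)$ has an eigenvalue $\alpha \neq 1$, with $\alpha^{\pm 2}$ not an eigenvalue of any $\rho((\sigma_{i}\gamma)^{2})$.
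\end{lemma}

\begin{proof}
The $\Qp$-Lie algebra $\mathfrak{g}$ of $V(G_{KF})$ spans $\mathfrak{sp}_{2n}$, and hence so does each of its non-zero ideals. It follows that $\mathfrak{g}$ is simple. For $\rho \in \mathcal{R}$ the Lie algebra of $V(G_{KF} \cap \ker \rho)$ is therefore $0$ or $\mathfrak{g}$.

Suppose that it is $0$. Then $\mathfrak{g}$ is a simple factor of the reductive Lie algebra of $\rho(G_{KF})$. A non-trivial representation of $\mathfrak{g}$ of dimension $2n$ is a conjugate $V^{\iota}$ of $V$ under an embedding of the coefficient field. Schur's lemma then gives $\rho \cong V^{\iota} \otimes \nu$ for a character $\nu$ of $G_{K}$. Since $\rho^{c} \cong \rho^{*}$ and $V$ has no self-twists, $\nu\nu^{c} = \eps^{-1}$. The composite of $\nu$ with the transfer is trivial on complex conjugation, so it equals $\eps^{-1}\eta$. Thus $\nu((\sigma_{i}\gamma)^{2}) = -1$. The eigenvalues of $\rho((\sigma_{i}\gamma)^{2})$ are then close to $-1$, while $\alpha$ is close to $1$, so $\rho$ imposes no condition.

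Let $N$ be the intersection of $G_{KF}$ with the kernels of the remaining $\rho$. It is normal in $G_{\Q}$. It contains the iterated commutators of the groups $G_{KF} \cap \ker\rho$, so $V(N)$ has Lie algebra $\mathfrak{g}$. For $\gamma \in N$ we have $\rho((\sigma_{i}\gamma)^{2}) = \rho(\sigma_{i}^{2})$, which has a fixed finite set of eigenvalues. Open subgroups of $V(N)$ are Zariski dense in $\Sp_{2n}$, so $V(\sigma_{i}\gamma)$ fails to be unipotent for some $\gamma \in N$ arbitrarily close to $1$. An eigenvalue $\alpha \neq 1$ which is close enough to $1$ has the required property.
\end{proof}

\end{document}
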